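\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}\newcommand{\T}{\mathbb{T}}\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cT}{\mathcal{T}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cW}{\mathcal{W}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}\newcommand{\HS}{\mathrm{HS}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\nn}[1]{\llbracket #1\rrbracket}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\lap}{\lessapprox}
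\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Gibbs dynamics with dissipation of small order]{Gibbs dynamics and vanishing
viscosity limit in 3d stochastic Gross--Pitaevskii equation with dissipation of
arbitrarily small order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We consider the renormalized defocusing cubic Schr\"odinger equation on the
three-dimensional torus, coupled to a heat bath which damps the frequency $k$ at the
rate $\gamma\la k\ra^s$. For all $\gamma>0$ and $0<s\le1$, the whole sequence of
stationary Galerkin approximations converges in law to a Markov process preserving the
complex $\Phi^4_3$ measure. This process is also the vanishing viscosity limit of
stochastic complex Ginzburg--Landau dynamics. Parabolic power counting requires $s>1$,
and $s=0$ is probabilistically critical. The main step is a bound on the linearized
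equation, obtained by integration by parts under the Gibbs measure, with no expansion
of the solution in trees.

\section{Introduction}

A Hamiltonian field at positive temperature is commonly modelled by adding friction and
noise, in the proportion that keeps the Gibbs measure invariant. Kobayashi and
Cugliandolo \cite{KC} used such equations for a complex field in three dimensions.
Fukuizumi, Hoshino and Inui \cite{FHI} justified, in two dimensions, the limits that
connect these models. The non relativistic limit is the stochastic Gross--Pitaevskii
equation
\begin{equation}\label{formal}
\partial_tu=-(i+\Gamma)\big((1-\Delta)u+|u|^2u-\infty\cdot u\big)+\sqrt{2\Gamma}\,\partial_tW,
\end{equation}
with a constant $\Gamma>0$ and a space-time white noise $\partial_tW$. Its Gibbs
measure does not depend on $\Gamma$. We work in the physical dimension three, where
this measure is the complex $\Phi^4_3$ measure, and ask how much dissipation is needed
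for the dynamics to be defined. We therefore take
\[
\Gamma=\gamma(1-\Delta)^{\frac s2-1},\qquad\gamma>0,
\]
so that the dissipation has order $s$. The Hamiltonian part of the equation and the
measure are left unchanged.

For $s=2$ the equation is parabolic. It was solved locally in time by Hoshino, Inahama
and Naganuma \cite{HIN}; see \cite{H} for global solutions. For $\gamma=0$ it is the
cubic Schr\"odinger equation. In two dimensions its Gibbs dynamics was constructed by
Bourgain \cite{B1}, and recovered as an inviscid limit by Zine \cite{Z}. In three
dimensions the problem is open, and it is critical for the probabilistic scaling of
Deng, Nahmod and Yue \cite{DNY1,DNY2}. The closest results concern the cubic wave
equation \cite{BDNY}, where the Duhamel integral gains a derivative, and Hartree
equations whose interaction is smooth enough for the Gibbs measure to be absolutely
continuous with respect to the free field \cite{B2,DNY1}.

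A heuristic count shows the role of $s$. The coefficient $\hat u(k)$ has size
$\la k\ra^{-1}$, and the nonlinear force on it has size about one. Dissipation alone
bounds the response by $\la k\ra^{-s}$, so a parabolic theory needs $s>1$. The force,
however, decorrelates in a time $\la k\ra^{-2}$, and the response should be
$\la k\ra^{-1-s/2}$. Thus the subcritical range is $s>0$, and for $s\le1$ the
construction must rely on dispersion.

We construct the dynamics for all $0<s\le1$. To our knowledge no such case was known.
We do not reach $s=0$ or $\gamma=0$, and our convergence is in law, not pathwise.

\section{Main results}

We fix $\gamma>0$ and $s\in(0,1]$, and use the following notation.
\begin{itemize}
\item $\T^3=(\R/2\pi\mathbb Z)^3$ has its normalized measure. We identify $\mathbb C$
with $\R^2$ and write $v\cdot w=\re(v\bar w)$ and $\la v,w\ra=\int v\cdot w$.
Gradients $\nabla$, adjoints and traces refer to this real inner product, and
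$(u\otimes u)w=\la u,w\ra u$. The symbol $\|\cdot\|$ is the $L^2$ norm or the operator norm.
\item $\Pi_K$ projects on the frequencies $|k|_\infty\le K$, and $E_K$ is its range.
Its kernel has $L^1$ norm $O(\log^3(2+K))$. For dyadic $K\ge2$ we put
$P_K=\Pi_K-\Pi_{K/2}$, and $P_1=\Pi_1$.
\item $\cC=(1-\Delta)^{-1}$, $\cA=i+\Gamma$ and $\gamma_k=\gamma\la k\ra^s$. The
measure $\mu$ on $H^{-1}$ is centered Gaussian with covariance $\cC$. Wick products
refer to $\mu$.
\item A \emph{test function} is a smooth real function $F$ of $\Pi_Ku$, for some $K$,
such that $F$, $\nabla F$, $\nabla^2F$ and $\la iu,\nabla F\ra$ are bounded. Constants
depend on $F$ only through $K$ and these bounds.
\item $N$ is a large integer. A quantity is \emph{negligible} if it is $O(N^{-D})$ for
every $D$. In the proofs $\kappa>0$ is arbitrarily small, and $a\prec b$ means
$a\le N^{C\kappa}b$ for large $N$, with $C$ independent of $\kappa$ and $N$.
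\end{itemize}

Let $g_N$ be the kernel of $\Pi_N\cC$, $c_N=g_N(0)$ and $m_N=8\int g_N^3$. Put
\[
V_N(u)=\frac14\int\wick{|\Pi_Nu|^4}+\frac{m_N}2\int\wick{|\Pi_Nu|^2},\qquad
H_N=\frac12\|u\|_{H^1}^2+V_N,\qquad d\rho_N\propto e^{-V_N}d\mu .
\]
Thus $\nabla V_N=\Pi_N(|\Pi_Nu|^2-4c_N+m_N)\Pi_Nu$. The truncation of \eqref{formal} is
\begin{equation}\label{eqN}
du_N=-\cA\nabla H_N(u_N)\,dt+\sqrt{2\Gamma}\,dW,\qquad u_N(0)\sim\rho_N,
\end{equation}
where $W$ is a cylindrical Wiener process. The modes outside $E_N$ are independent
Ornstein--Uhlenbeck processes, and we discard them whenever $N$ is fixed. On $E_N$,
\eqref{eqN} is a stationary elliptic diffusion with Lyapunov function $H_N$. Its
generator satisfies
\begin{equation}\label{form}
-\int\varphi\,\cL_Nf\,d\rho_N=\int\la\cA\nabla\varphi,\nabla f\ra\,d\rho_N ,
\end{equation}
and time reversal replaces $\cA$ by $\cA^*=-i+\Gamma$.

The first result concerns the linearized equation. We remove a rank one term, which
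comes from the mass, and add a damping on the frequencies $|k|\lesssim N^{1/4}$.

\begin{thm}\label{thm:lin}
Let $\eta=N^{s/8}$, let $\Lambda$ be the multiplier $(\eta^2-\gamma_k)_+$, and let
$U(t):E_N\to E_N$ solve
\[
\partial_tU=-\cA\big(\nabla^2H_N(u_N)-4u_N\otimes u_N\big)U-\Lambda U,\qquad U(0)=1 .
\]
For every $\varepsilon>0$, outside an event of negligible probability,
$\|U(t)\|\le N^\varepsilon e^{-\eta^2t}$ for all $t\in[0,1/\eta]$.
\end{thm}

The potential in this equation has size $N$, so the theorem rests on cancellations.
For a Gaussian process they follow from random tensor estimates \cite{DNY2}, that is,
from the noncommutative Khintchine inequality \cite{K}. That inequality can be proved
by Gaussian integration by parts \cite{T}. We integrate by parts under the Gibbs
measure instead, separately at each time, as in the classical KMS condition \cite{AS}.
The linearized flow then takes the place of the covariance; it is a Stein kernel in the
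sense used in \cite{C}. A bound on the linearized flow therefore improves itself.

One interaction, in which a small momentum is exchanged, is not small in norm. It
appears as a critical term in \cite{DNY1}. We invert it using the cancellation in the
linear response of the density, which is familiar from \cite{LS} and from the irregular
chains of \cite{DH}.

Theorem \ref{thm:lin} is proved in Section \ref{sec:lin}. The noise controls the low
frequencies, in the spirit of \cite{HM}, and we obtain the next estimate in Section
\ref{sec:grad}.

\begin{thm}\label{thm:grad}
Let $F$ be a test function, $\lambda\ge1$ and $f_N=\lambda(\lambda-\cL_N)^{-1}F$. For
every $\varepsilon>0$,
\[
\|\nabla f_N\|_{L^2(\rho_N)}\lesssim\lambda N^{\frac12-\frac s4+\varepsilon}.
\]
\end{thm}

The energy identity gives only the exponent $1-s/2$. Any exponent below $1/2$ is enough
to remove the cut-off. To compare functions of different measures $\rho_N$ we use the
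following maps, constructed in Section \ref{sec:gibbs}.

\begin{prop}\label{prop:rho}
There are a probability measure $\rho$ on $H^{-1}$ and Borel bijections $S_N$ of
$H^{-1}$ such that, for every $\varepsilon>0$,
\[
\sup_u\|S_Nu-u\|\lesssim N^{-\frac12+\varepsilon},\qquad
\|(S_N)_*\rho_N-\rho\|_{TV}\lesssim N^{-1+\varepsilon}.
\]
Smooth Fourier cut-offs lead to the same weak limit $\rho$.
\end{prop}

Thus $\rho$ is the complex $\Phi^4_3$ measure. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\gamma>0$ and $0<s\le1$. There is a stationary Markov process $u$ with marginal
$\rho$ such that, for every $K$,
\[
\Pi_Ku_N\longrightarrow\Pi_Ku\quad\text{in law in }C([0,\infty);E_K)
\quad\text{as }N\to\infty .
\]
Its semigroup $e^{t\cL}$ is strongly continuous on $L^2(\rho)$. For test functions
$F,F'$ we have $(e^{t\cL_N}F)\circ S_N^{-1}\to e^{t\cL}F$ in $L^2(\rho)$, and
$f=\lambda(\lambda-\cL)^{-1}F$ satisfies
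\begin{gather}
\|f_N\circ S_N^{-1}-f\|_{L^2(\rho)}\lesssim\lambda N^{-s/9}\qquad(\lambda\ge1),\label{rate}\\
\lim_{\lambda\to\infty}\lambda\int F'(F-f)\,d\rho=\int\la\cA\nabla F',\nabla F\ra\,d\rho.\label{gen}
\end{gather}
\end{thm}

By \eqref{gen}, the limit retains the generator of \eqref{formal} in the weak form
\eqref{form}, including its Hamiltonian part.

Next, replace $\Gamma$ by $\Gamma+\nu$ in \eqref{eqN}, both in $\cA$ and in the noise,
and call the solution $u_N^\nu$. For $\nu>0$ this is a stochastic complex
Ginzburg--Landau equation with a lower order term.

\begin{cor}\label{cor:visc}
For $\nu\in(0,1]$, $u_N^\nu$ converges in law to a stationary Markov process $u^\nu$
with marginal $\rho$, and $u^\nu\to u$ in law as $\nu\to0$. Moreover $u_N^\nu\to u$
whenever $N\to\infty$ and $\nu\to0$, with no relation between the two parameters. The
topology is that of Theorem \ref{thm:main}.
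\end{cor}

The remaining sections follow the order of the argument. Section \ref{sec:gibbs} treats
the Gibbs measure, and Sections \ref{sec:lin} and \ref{sec:grad} the two estimates.
Section \ref{sec:lim} proves Theorem \ref{thm:main} and Corollary \ref{cor:visc}.
Appendix \ref{app} contains the lattice point counting.

\section{Gibbs measure}\label{sec:gibbs}

In this section $a\lap b$ means $a\le C(\log N)^Cb$, where $C$ may depend on $\kappa$.
Call an even multiplier $0\le\chi\le1$ \emph{admissible} if $\chi(k)=1$ for
$|k|_\infty\le N/4$, $\chi(k)=0$ for $|k|_\infty>N$, its kernel has $L^1$ norm
$\lesssim\log^3N$, and $\sum_{|k-k'|=1}|\chi(k)-\chi(k')|\lesssim N^2$. This class is
convex. It contains $\Pi_{N'}$ for $N/2\le N'\le N$, as well as smooth cut-offs.
Replacing $\Pi_N$ by $\chi$ defines $g$ (the kernel of $\chi^2\cC$), $m$, $V$ and
$\rho_\chi$. We have $0\le m\lap1$, and summation by parts gives $|x||g(x)|\lap1$.

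\subsection{Moment bounds}
Put $\cM_K(u)=\int\wick{|\Pi_Ku|^2}$ and
\[
\nn u=\max_{1\le K\le N}\Big\{K^{-\frac12}\|\Pi_Ku\|_\infty
+K^{-\frac32}\big\|\Pi_K\wick{|\chi u|^2\chi u}\big\|_\infty
+K^{\frac12}|\cM_N(u)-\cM_K(u)|\Big\}.
\]

\begin{lem}\label{lem:mom}
Uniformly over admissible $\chi$, we have $\log\int\exp(\nn u^{1/2})\,d\rho_\chi\lap1$.
\end{lem}

\begin{proof}
We follow Barashkov and Gubinelli \cite{BG}. The argument is short because logarithms
may be lost. Let $(Y_t)_{t\le1}$ be a Brownian motion in $E_N$ with $Y=Y_1\sim\mu$. For
continuous $\mathcal F$, bounded below and of polynomial growth, the Bou\'e--Dupuis
formula \cite{BD,BG} states that
\[
-\log\int e^{-\mathcal F}d\mu=\inf_{\theta\text{ adapted}}
\E\Big[\mathcal F\Big(Y+\int_0^1\theta_t\,dt\Big)+\frac12\int_0^1\|\theta_t\|_{H^1}^2dt\Big].
\]
Let $\cN_t=\chi\wick{|\chi Y_t|^2\chi Y_t}$, Wick ordered for the law of $Y_t$. Put
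$Z=\int_0^1\cC\cN_t\,dt$, $X=Y-Z$, $\theta_t=-\cC\cN_t+\upsilon_t$ and
$\Upsilon=\int_0^1\upsilon_t\,dt$. Since $\cN$ is a martingale, the expectation above
for $\mathcal F=V$ is a constant plus
\[
\E\Big[\mathcal R+\frac12\int_0^1\|\upsilon_t\|_{H^1}^2dt\Big],\qquad
\mathcal R=V(X+\Upsilon)-V(X)-\la\cN_1,\Upsilon\ra .
\]

We suppress $\chi$ and the component indices in products, and write
$B^\alpha=B^\alpha_{\infty,\infty}$. The $k$-th Fourier coefficient of $\wick{Y^2}Z$ has
components in the chaoses of order $5$, $3$ and $1$. Up to logarithms their variances
are at most
\[
\sum_l\la k-l\ra^{-1}\la l\ra^{-4},\qquad\sum_l\la k-l\ra^{-2}\la l\ra^{-3},\qquad\la k\ra^{-2},
\]
and each is $\lap\la k\ra^{-1}$. Wick's formula also shows that $(\cM_N-\cM_K)(Y)$ and
$\la(1-\Pi_K)Y,Z\ra$ are centered with variance $\lap K^{-1}$. By hypercontractivity
there is $\zeta\ge1$, with all moments $\lap1$, which bounds the norms of
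\[
\wick{Y^n}\in B^{-n/2}\ \ (n\le3),\qquad Z\in B^{1/2},\qquad\wick{Y^2}Z\in B^{-1},
\]
and the numbers $K^{1/2}|(\cM_N-\cM_K)(X)|$. All frequencies are $O(N)$, so endpoint
product estimates cost only $\log N$. Enlarging $\zeta$, it also bounds
$\wick{X^n}\in B^{-n/2}$ and $\wick{X^3}-\wick{Y^3}\in B^{-1}$. For $f$ with such
frequencies,
\begin{equation}\label{dual}
\Big|\int f\varphi\Big|\lap\|f\|_{B^{-\alpha}}\|\varphi\|_{L^1}^{1-\alpha}
\|\varphi\|_{W^{1,1}}^\alpha,\qquad0\le\alpha\le1 .
\end{equation}
With $h=\chi\Upsilon$, Taylor expansion and \eqref{dual} give
\[
\tfrac14\|h\|_{L^4}^4-\mathcal R\lap\zeta\big(\|h\|_{H^1}+\|h\|_{H^1}\|h\|
+\|h\|_{H^1}^{1/2}\|h\|_{L^4}^{5/2}\big).
\]
Young's inequality yields $-\mathcal R-\frac14\|\Upsilon\|_{H^1}^2\lap\zeta^C$.

We also have $\nn{X+\Upsilon}\lap\zeta(1+\|\Upsilon\|_{H^1})^3$. For the linear and mass
terms this follows from Bernstein's inequality. For the cubic term, let $\varphi$ be a
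translate of the kernel of a smooth projection to frequencies $\lesssim K$. Then
$H^1\subset L^6$ bounds the quantities
\[
\|\varphi h\|_{W^{1,1}},\qquad
\|\varphi h^2\|_{L^1}^{1/2}\|\varphi h^2\|_{W^{1,1}}^{1/2},\qquad\|\varphi h^3\|_{L^1}
\]
by $CK^{3/2}(1+\|h\|_{H^1})^3$, and \eqref{dual} applies.

Now use the variational formula for $V-\min(\nn\cdot^{1/2},R)$ with arbitrary
$\upsilon$, and for $V$ with $\upsilon=0$. Subtract, and let $R\to\infty$.
\end{proof}

\subsection{Change of the cut-off}

\begin{prop}\label{prop:tr}
Let $\chi_0,\chi_1$ be admissible. There is a smooth diffeomorphism $\Psi$ of $E_N$ with
\[
\sup_u\|\Psi u-u\|\prec N^{-1/2},\qquad\sup_u\|D\Psi(u)-1\|\prec N^{-1}.
\]
The density $p$ of $(\Psi^{-1})_*\rho_{\chi_1}$ with respect to $\rho_{\chi_0}$ satisfies
$|p-1|\prec N^{-1}$ outside a set which is negligible for both measures.
\end{prop}

\begin{proof}
We use finitely many renormalization steps with the usual power counting \cite{P}; see
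\cite{S} for the link with transport maps. Let $\chi=(1-\theta)\chi_0+\theta\chi_1$. Our
aim is to write $\partial_\theta V$ as a divergence plus a small term. Assume that
$\ell=1/\kappa$ is an integer, and put $K_j=N^{j\kappa}$ and $E^j=E_{K_j}$.

\emph{Step 1: polynomials.} On $E^j$ consider
\[
Q(u)=\sum_n\int dx\int q_n(dy)[u(x+y_1),\dots,u(x+y_n)],\qquad
\|Q\|_j=\sum_nK_j^{n/2}|q_n|.
\]
Here $q_n$ is a measure with values in the $n$-linear forms on $\R^2$, and $|q_n|$ is
its total variation. Polynomial vector fields are defined likewise, without the integral
in $x$. Each polynomial below carries the kernels produced by its construction, and has
degree bounded in terms of $\kappa$. If $\|u\|_\infty\le K_j^{1/2}$, then
\begin{equation}\label{eval}
|Q(u)|\le\|Q\|_j,\qquad\|Y(u)\|_\infty\le\|Y\|_j,\qquad\|DY(u)\|\lesssim K_j^{-1/2}\|Y\|_j .
\end{equation}

Let $\cC_j=\cC(\Pi_{K_j}-\Pi_{K_{j-1}})$. Its kernel is $\lesssim K_j$ in $L^\infty$ and
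$\lap K_{j-1}^{-2}$ in $L^1$. Let $\E_j$ be integration over this shell under $\mu$, and
let $\mathfrak N_j$ be the number operator of the shell. Contracting two legs costs
$O(K_j)$, and projecting a leg costs logarithms. Hence Wick ordering, its inverse,
$\E_j$ and $\mathfrak N_j^{-1}(1-\E_j)$ all have norm $\lap1$ for $\|\cdot\|_j$.

Given a vector field $F_j$ with $\|F_j\|_j\lap K_j^{3/2}$, put
\begin{gather*}
\delta_jY=\la\cC^{-1}u+F_j,Y\ra-\operatorname{div}Y,\\
\cY Q=\cC_j\nabla\mathfrak N_j^{-1}(1-\E_j)Q,\qquad\cT Q=-\la F_j,\cY Q\ra .
\end{gather*}
Then $Q=\E_jQ+\delta_j\cY Q+\cT Q$, and
\begin{equation}\label{YT}
\|\cY Q\|_j\lap N^{2\kappa}K_j^{-5/2}\|Q\|_j,\qquad
\|\cT Q\|_j\lap N^{2\kappa}K_j^{-1}\|Q\|_j .
\end{equation}
Iterating, with $Q^\flat=\E_j(1+\cT+\cT^2)Q$, we obtain
\begin{equation}\label{poisson}
Q=Q^\flat+\delta_j\cY(1+\cT+\cT^2)Q+\cT^3Q .
\end{equation}
We use only $j\ge3$, for which $N^{2\kappa}\le K_{j-1}$.

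\emph{Step 2: the forces.} Put $F_\ell=\nabla V$, and define $F_{j-1}$ by
$\la F_{j-1},z\ra=\la F_j,z\ra^\flat$ for $z\in E^{j-1}$. The parameter $z$ is an extra
leg of weight one. By downward induction, $F_j$ is the Wick cube on $E^j$ (with the
cut-off $\chi$ if $j=\ell$) plus an odd term of norm $\lap N^{2\kappa}K_j^{1/2}$.
Indeed, $\E_j$ maps the Wick cube to the Wick cube, the new terms obey the bound by
\eqref{YT}, and passing from $\|\cdot\|_j$ to $\|\cdot\|_{j-1}$ gains
$(K_{j-1}/K_j)^{1/2}$ on odd terms. In particular $\|F_j\|_j\lap K_j^{3/2}$.

Let $Z$ be a vector field on $E^{j-1}$. Substituting $z=Z(\Pi_{K_{j-1}}u)$ in
\eqref{poisson} gives
\begin{equation}\label{lift}
\delta_{j-1}Z=\delta_j(Z-\cK_jZ)-R_j[Z],
\end{equation}
where $\cK_j(u)z=\cY(1+\cT+\cT^2)\la F_j,z\ra$ and $R_j[z]=\cT^3\la F_j,z\ra$. By
\eqref{YT}, $\|\cK_j\|_j\lap1$ and $\|R_j\|_j\prec1$.

\emph{Step 3: power counting.} Put $Q_\ell=\partial_\theta V$, so that
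$\|Q_\ell\|_\ell\lap N^2$. Define $Q_{j-1}=Q_j^\flat$, dropping the constant in its Wick
expansion. We claim that
\begin{equation}\label{xj}
x_j:=K_j^{-2}\|Q_j\|_j\prec N^{-1},\qquad2\le j<\ell .
\end{equation}

Let $V^{(4)}$ be the quartic Wick term of $V$. Then $\partial_\theta V^{(4)}$ lies in
the fourth chaos. It is annihilated by $\E_\ell$, because $\partial_\theta\chi$ vanishes
for $|k|_\infty\le N/4$. Hence, up to a term with $\|\cdot\|_\ell\prec1$,
\[
Q_{\ell-1}=\frac{\partial_\theta m}2\int\wick{|u|^2}
-\E_\ell\la\nabla V^{(4)},\cC_\ell\nabla\mathfrak N_\ell^{-1}\partial_\theta V^{(4)}\ra,
\]
and $\|Q_{\ell-1}\|_\ell\prec N$. To find the second chaos of the last term,
differentiate twice in a direction $z\in E^{\ell-1}$ and integrate against $\mu$. By
orthogonality of the chaoses, only the terms with one derivative on each factor remain.
They give
\[
-2\int\partial_zV^{(4)}\,\partial_z\partial_\theta V^{(4)}d\mu
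=-\partial_\theta\int(\partial_zV^{(4)})^2d\mu=-8\,\partial_\theta\la z,g^3*z\ra .
\]
So the second chaos of $Q_{\ell-1}$ is $\frac12\wick{\la u,\sigma*u\ra}$, with
$\sigma=\partial_\theta(m\delta_0-8g^3)$, up to a kernel of variation $\prec N^{-1}$.
The choice of $m$ gives $\int\sigma=0$. Moreover
\[
\int|x||\sigma|\lap\|\partial_\theta g\|_{L^1}\|g\|_\infty\lap N^{-1}.
\]
On $E^j$ we may replace $\sigma$ by $\Pi_{K_j}\sigma$, whose variation is $\lap K_j/N$
by Bernstein's inequality. This proves \eqref{xj} for $j=\ell-1$.

For $3\le j<\ell$ we have $\|Q_j^\flat-\E_jQ_j\|_j\lap N^{2\kappa}K_jx_j$, and $\E_j$
keeps the Wick kernels unchanged. Terms of order at least four gain $(K_{j-1}/K_j)^2$
under the change of norm. The quadratic kernel changes by $\lap N^{2\kappa}x_j$. All
polynomials are even, so
\[
x_{j-1}\lap x_j+N^{C\kappa-1}+\frac{N^{2\kappa}}{K_{j-1}}\sum_{j\le i<\ell}x_i .
\]
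Only logarithms accumulate in this recursion, and \eqref{xj} follows.

\emph{Step 4: the vector field.} Put $Z_2=0$ and
$Z_j=\cY(1+\cT+\cT^2)Q_j+(1-\cK_j)Z_{j-1}$. By \eqref{poisson} and \eqref{lift},
\[
\partial_\theta V=\text{const}+\delta_\ell Z_\ell+R,\qquad
R=Q_2+\sum_{j=3}^\ell\big(\cT^3Q_j-R_j[Z_{j-1}]\big).
\]
Evaluate on $\{\nn u<N^{\kappa'}\}$, with $\kappa'$ so small that all the powers of
$N^{\kappa'}$ lost in \eqref{eval} together are at most $N^\kappa$. By \eqref{YT} and
\eqref{xj}, $\|Z_j\|_\infty+\|DZ_j\|\prec N^{-1}$ for $j<\ell$. Therefore
\begin{equation}\label{Zb}
\|Z_\ell\|_\infty\prec N^{-1/2},\qquad\|DZ_\ell\|\prec N^{-1},\qquad|R|\prec N^{-1}.
\end{equation}

In the kernel formulas for $Z_\ell$, replace each $\Pi_{K_j}u(x)$ by a smooth
$O(1)$-Lipschitz truncation of it at height $2N^{\kappa'}K_j^{1/2}$. The resulting field
$Z$ equals $Z_\ell$ on the above set, and satisfies the first two bounds of \eqref{Zb}
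everywhere. Redefine
$R=\partial_\theta V-\int\partial_\theta V\,d\rho_\chi-\delta_\ell Z$. This function has
mean zero and is bounded by $(N+\|u\|)^C$. By Lemma \ref{lem:mom}, it still satisfies
$|R|\prec N^{-1}$ on $\{\nn u<N^{\kappa'}\}$, and the integral of $|R|$ over the
complement is negligible.

\emph{Step 5: the flow.} Let $\Psi_\theta$ be the flow of $-Z$, and let $p_\theta$ be
the density of $(\Psi_\theta^{-1})_*\rho_\chi$ with respect to $\rho_{\chi_0}$. Since
$\partial_\theta\rho_\chi=\operatorname{div}(Z\rho_\chi)-R\rho_\chi$, we have
$\partial_\theta p_\theta=-(R\circ\Psi_\theta)p_\theta$. Gronwall's inequality gives
$|p_1-1|\le N^{C\kappa-1}+e$, where $e\ge0$ has negligible integral. Thus $\Psi=\Psi_1$
has the required properties.
\end{proof}

\begin{proof}[{\bfseries Proof of Proposition \ref{prop:rho}}]
Let $\Psi_{N',N}$ be the map for $(\Pi_{N'},\Pi_N)$, extended by the identity on the
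higher modes. For $2^{n-1}\le N<2^n$ put
\[
S_N=\lim_{l\to\infty}\Psi_{2^l,2^{l+1}}\circ\dots\circ\Psi_{2^n,2^{n+1}}\circ\Psi_{N,2^n}.
\]
The displacements are summable in $L^2$, and the Lipschitz constants of the maps and
their inverses, for the $L^2$ distance, have bounded products. So the compositions and
their inverses converge uniformly, and $S_N$ is a bijection. By Proposition
\ref{prop:tr}, $(S_N)_*\rho_N$ is Cauchy in total variation at the stated rate. The last
assertion is Proposition \ref{prop:tr} with a smooth $\chi_0$.
\end{proof}

\section{Linearized equation}\label{sec:lin}

We put $\eta=N^{s/8}$, $L=\eta^{1/4}$ and $M=L^{1/16}$, and take $\kappa\ll s$.

\subsection{An auxiliary process}
Fix $\psi\in C_b^\infty(\R)$ with $\psi(x)=x$ on $[-1,1]$, and let
\[
\tilde H=H_N-\psi\big(\tfrac12\cM_N^2-\tfrac12\cM_L^2\big).
\]
The Gibbs measure of $\tilde H$ has a density with respect to $\rho_N$ which is bounded
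above and below. Until Section \ref{ss:end}, $u$ is the stationary solution of
\eqref{eqN} with $\tilde H$ in place of $H_N$. Put $\cV=\nabla^2\tilde H(u)-\cC^{-1}$
and $r=\cC\nabla\tilde H(u)-u$. If $\nn u\le2N^\kappa$, the argument of $\psi$ is
$\prec L^{-1/2}$, and
\begin{gather}
\cV w=\Pi_N\big[(|u|^2-4c_N)w+2u(1-2\Pi_0)(u\cdot w)\big]+\mathcal Ew,
\qquad\|\mathcal E\|\prec L,\label{V}\\
\|P_Ku\|_\infty\prec K^{1/2},\qquad\|P_Kr\|_\infty\prec K^{-1/2}.\label{ur}
\end{gather}

Let $\Omega$ be a sufficiently large fixed power of $N$. Let $\mathsf P$ be a smooth
even cut-off to the time frequencies $|\omega|\le\Omega$, equal to one for
$|\omega|\le\Omega/2$. For an interval $I\subset[0,1/\eta]$ write
$v_I=\mathsf P(\mathbf 1_Iv)$. Call the path \emph{regular} on $I$ if
\begin{equation}\label{reg}
\sup_I\nn{u(t)}\le N^\kappa,\qquad\|u_I-\mathbf 1_Iu\|_{L^4(\R;E_N)}\le N^{-20}.
\end{equation}
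This fails with probability at most $\exp(-N^c)$. Indeed, apply Lemma \ref{lem:mom} on
a time grid of mesh $N^{-C}$. Near the values on the grid the drift is at most $N^C$.
Gaussian bounds for the noise then give the first inequality, and
$\|u\|_{C^{1/4}}\le N^C$, which implies the second. The same argument applies to $u_N$.

\subsection{Deterministic estimates}
On $\cH=L^2(\R;E_N)$ define the multipliers
\[
J=\big(\eta+|\omega+\la k\ra^2|\big)^{-1/2},\qquad
J_0=J\mathbf 1_{|\omega|\le\Omega},\qquad
T_d=J^{-2}\frac{\cA}{d_k+i(\omega+\la k\ra^2)}.
\]
We write $T$ for the choice $d_k=\eta+\gamma_k$, and $T'$ for
$d_k=\eta+(\gamma_k-\eta^2)_+$. Both have norm $O(1)$. We have $\|J\|\le\eta^{-1/2}$.
Also $J:\cH\to L^4_tL^2_x$ and $J_0:\cH\to L^\infty_tL^2_x$ have norm $\prec1$.

For $a\in\mathbb Z^3\setminus\{0\}$, let $a_*$ be the primitive vector in the direction
of $a$, and let
\[
\beta(a)=\frac1{|a|}+\frac1{\eta|a_*|},
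\]
regarded as a spatial multiplier. For $x\in\cH$ and $y=J_0x$ put
\begin{gather*}
G(v)x=(\Pi_L-\Pi_0)(v\cdot y),\qquad G'(v)x=\beta^{1/2}(1-\Pi_L)(v\cdot y),\\
B(v,v')x=J_0\Pi_N\big[(v\cdot v')y+v(1-2\Pi_L)(v'\cdot y)+v'(1-2\Pi_L)(v\cdot y)\big].
\end{gather*}
The first two operators take values in $L^2(\R\times\T^3;\R)$. Let $G=G(u_I)$ and
$B=B(u_I,u_I)-4c_NJ_0\mathbf 1_IJ_0$. If \eqref{reg} holds up to a factor two, then
\eqref{V} gives
\begin{equation}\label{W}
\cW:=J\mathbf 1_I\cV J=4G^*G+B+\mathcal E',\qquad\|\mathcal E'\|\prec L/\eta .
\end{equation}

\begin{prop}\label{prop:key}
Let $I=[0,1/\eta]$. Outside an event of negligible probability,
\begin{equation}\label{key}
\|G\|\prec1,\qquad\|B\|+\|GTG^*\|+\|GT'G^*\|\prec L^{-1/4}.
\end{equation}
\end{prop}

Since $(1+4TG^*G)^{-1}=1-4TG^*(1+4GTG^*)^{-1}G$, the bounds \eqref{W} and \eqref{key} imply
\begin{equation}\label{inv}
\|(1+T\cW)^{-1}\|+\|(1+T'\cW)^{-1}\|\prec1 .
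\end{equation}

For a linear operator-valued map $v\mapsto X(v)$, let $X_j=X(J_0e_j)$, where $(e_j)$ is
an orthonormal basis of $\Pi_{8K}\cH$. Put
\[
\sigma_K(X)^2=K^{-2}\max\Big\{\Big\|\sum_jX_j^*X_j\Big\|,\Big\|\sum_jX_jX_j^*\Big\|\Big\}.
\]

\begin{lem}\label{lem:sig}
Let $K\ge\eta^{1/2}/8$, $\|v\|_\infty^2\prec K$, $\|v\|^2\prec K/\eta$ and
$\|T_*\|\lesssim1$. Then
\[
\sigma_K(G')^2\prec\frac1L,\qquad
\sigma_K(B(\cdot,v))^2\prec\frac1\eta+\|G'(v)\|^2,\qquad
\sigma_K\big(G(\cdot)T_*G(v)^*\big)^2\prec\frac1\eta .
\]
\end{lem}

\begin{proof}
We have $\int J_0^2\,d\omega\prec1$. For an even spatial multiplier $b$, Plancherel's
identity therefore gives
\begin{equation}\label{pl}
\sum_j\|b(J_0e_j\cdot y)\|^2\prec\|y\|^2\sup_k\sum_{|a-k|_\infty\le8K}b(a)^2 .
\end{equation}
For $G'$, the first norm in the definition of $\sigma_K$ is $\prec K^2/\eta$, by
\eqref{pl} and \eqref{A1}. The second is
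$\prec\sup_{|a|>L}\beta(a)(K^2\beta(a)+K)\lesssim K^2/L$, by \eqref{A3}.

The operator $B(v',v)$ is symmetric. Fix $\|x\|=1$ and $y=J_0x$, and put $y'=J_0x'$. Then
\[
\la x',B(v',v)x\ra=\int\re\big(vy\,\overline{v'y'}\big)
+2\la(1-\Pi_L)(v\cdot y),v'\cdot y'\ra-2\la\Pi_L(v'\cdot y),v\cdot y'\ra .
\]
Sum the squares over $v'=J_0e_j$ and over an orthonormal basis of vectors $x'$. By
\eqref{A4}, \eqref{A3} and \eqref{pl} respectively, the three terms contribute at most
\[
K^2/\eta,\qquad K^2/\eta+K^2\|G'(v)\|^2,\qquad KL^3/\eta^2,
\]
up to $N^{C\kappa}$. This proves the second bound.

Finally, let $z$ be a real unit vector with spatial frequencies $0<|a|_\infty\le L$.
Plancherel's identity, Bernstein's inequality and \eqref{A3} give, in this order,
\begin{equation}\label{three}
\|G(v)\|_\HS^2\prec\frac{L^3K}\eta,\qquad\|J_0zJ_0\|^2\prec\frac{L^3}\eta,\qquad
\|J_0zJ_0\Pi_{8K}\|_\HS\prec K .
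\end{equation}
For the last map in the lemma, the first norm is $\prec L^3K/\eta^2$ by \eqref{pl}. The
second is at most $\sup_z\|G(v)T_*^*J_0zJ_0\|_\HS^2\prec L^6K/\eta^2$. Both are
$\prec K^2/\eta$.
\end{proof}

\subsection{Integration by parts}\label{ss:ibp}
Fix $I=[0,h]$ with $h\le1/\eta$. Consider the inequalities \eqref{reg} together with
\begin{equation}\label{apriori}
\|G\|\le2M,\qquad\|(1+T\cW)^{-1}\|\le M^2 .
\end{equation}
Let $0\le\vartheta\le1$ be a function on $C(I;E_N)$ with Lipschitz constant $N^C$,
supported where these inequalities hold up to a factor two. A product of cut-offs of
their left sides is such a function, and it equals one where they hold. Put
$\varpi=\mathbb P(\vartheta<1)$.

Given $u(t')$, the future and the past are independent diffusions with drifts
$-\cA\nabla\tilde H$ and $-\cA^*\nabla\tilde H$. Drive them by two noises independent of
$u(t')$, and let $\cU(t,t')$ be the derivative of $u(t)$ with respect to $u(t')$. Then
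$\cU(t',t')=1$ and
\[
\partial_t\cU=-\cA\nabla^2\tilde H\,\cU\quad(t>t'),\qquad
-\partial_t\cU=-\cA^*\nabla^2\tilde H\,\cU\quad(t<t').
\]
Solving these equations gives, for the integral operator on $L^2(I;E_N)$,
\begin{equation}\label{UZ}
\cU=e^{\eta t}J\cZ J\cA^{-1}e^{-\eta t}+e^{-\eta t}J\cZ^*J(\cA^*)^{-1}e^{\eta t},
\qquad\cZ=(1+T\cW)^{-1}T .
\end{equation}
On the support of $\vartheta$, two applications of Duhamel's formula show that the
kernel $\cU$ is bounded and Lipschitz, with constants at most $N^{10}$.

Multiplication by $\mathbf 1_Ie^{\pm\eta t}$ is uniformly bounded for the norm
$\|J^{\kappa-1}\cdot\|$. After modulation and scaling, this is the boundedness of sharp
cut-offs on $H^{(1-\kappa)/2}(\R)$. Hence
$\|J^{-1}\mathsf P\mathbf 1_Ie^{\pm\eta t}J\|\lesssim\Omega^\kappa\prec1$, and
\eqref{UZ} yields
\begin{equation}\label{Theta}
\mathsf P\mathbf 1_I\,\cU\,\mathbf 1_I\mathsf P=J_0\Theta J_0,\qquad\|\Theta\|\prec M^2
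\quad\text{on the support of }\vartheta .
\end{equation}

Let $\phi:\cH\to\cH$ be smooth on band limited functions, with $\|\phi(u_I)\|\le N^C$
and $D\phi(u_I)$ bounded on the support of $\vartheta$. Recall that
$u+r=\cC\nabla\tilde H(u)$. Integrate by parts in $u(t')$ under $e^{-\tilde H}$, and
then integrate over $t'\in I$. For an orthonormal basis $(e_j)$ of $\cH$ we find
\begin{equation}\label{ibp}
\E\big[\vartheta\la u_I+r_I,\phi(u_I)\ra\big]
=\E\Big[\vartheta\sum_j\big\la J_0e_j,D\phi(u_I)J_0\Theta\cC e_j\big\ra\Big]+O(N^C\varpi).
\end{equation}
The sum is the trace of $D\phi\,\mathsf P\mathbf 1_I\cU\cC\mathbf 1_I\mathsf P$, which
exists since $\mathsf P\mathbf 1_I$ is Hilbert--Schmidt. The error contains the
derivatives of $\vartheta$, which vanish almost everywhere on $\{\vartheta=1\}$.

From now on write $u^K=P_Ku_I$ and $r^K=P_Kr_I$. Let $X(v,v')$ be $B(v,v')$ or
$G(v)T_*G(v')^*$. For given $K,K'$, define the contraction
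\[
X[\Theta]=\sum_jX(P_KJ_0e_j,P_{K'}J_0\Theta\cC e_j).
\]

\begin{lem}\label{lem:stein}
Let $K'\le8K$ and $\alpha\ge1/N$, and let $X_0$ be deterministic with
$\|X_0\|_\HS\le N^C$. Suppose that, on the support of $\vartheta$,
\[
\|X(r^K,u^{K'})\|+\|X[\Theta]-X_0\|\le\alpha,\qquad
\sigma_K(X(\cdot,u^{K'}))+\sigma_K(X(u^K,\cdot))\le\sigma .
\]
Then $\|X(u^K,u^{K'})-X_0\|\prec\alpha+M\sigma$, except with probability
$N^C(\varpi+e^{-\log^3N})$. The same holds for $G'(u^K)$ if $\|G'(r^K)\|\le\alpha$ and
$\sigma_K(G')\le\sigma$.
\end{lem}

\begin{proof}
Passing to $\big(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\big)$, we may assume that
all operators are symmetric. Let $p=\lceil\log^3N\rceil$, and let $b\prec M^2$ bound
$\|\Theta\|$. Rescale so that $\alpha+\sqrt{pb}\,\sigma$ is a small absolute constant.
Put $Y=X(u^K,u^{K'})-X_0$ and
\[
\Sigma=\tr Y^{2p},\qquad\Phi(Y)=\frac1{2p}\log(1+\Sigma),\qquad
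D\Phi[A]=\frac{\tr(AY^{2p-1})}{1+\Sigma}.
\]
We have $\|Y\|_\HS\le N^C$ on the support of $\vartheta$, and $|D\Phi[A]|\le\|A\|_\HS$.
For families of symmetric operators,
\begin{equation}\label{hess}
\sum_j|D^2\Phi[A_j,A_j']|\le4p\Big\|\sum_jA_j^2\Big\|^{1/2}\Big\|\sum_jA_j'^2\Big\|^{1/2}
\frac{\tr Y^{2p-2}}{1+\Sigma}.
\end{equation}
Indeed, when the derivative falls on the numerator, diagonalize $Y$ and use
$\frac{x^{2p-1}-y^{2p-1}}{x-y}\le p(x^{2p-2}+y^{2p-2})$. When it falls on the
denominator, use $(\tr AY^{2p-1})^2\le\Sigma\tr(A^2Y^{2p-2})$. In both cases conclude by
the Cauchy--Schwarz inequality.

Apply \eqref{ibp} with $\la v,\phi\ra=D\Phi[X(P_Kv,u^{K'})]$. This gives
\[
\E\frac{\vartheta\Sigma}{1+\Sigma}
=\E\,\vartheta\Big\{D\Phi\big[X[\Theta]-X_0-X(r^K,u^{K'})\big]
+\sum_jD^2\Phi[A_j,A_j']\Big\}+O(N^C\varpi).
\]
Here $(e_j)$ is a basis of $P_K\cH$, $A_j=X(J_0e_j,u^{K'})$, and $A_j'$ is the derivative
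of $Y$ in the direction $J_0\Theta\cC e_j$. Mixing a family by a matrix of norm $c$
increases $\|\sum A_j^2\|^{1/2}$ by at most the factor $c$. Since
$\|\Theta\cC P_K\|\lesssim bK^{-2}$, the product of the two norms in \eqref{hess} is
$\lesssim b\sigma^2$. Therefore
\[
\E\frac{\vartheta\Sigma}{1+\Sigma}\le\frac1{24}\,
\E\,\vartheta\,\frac{\tr|Y|^{2p-1}+\tr Y^{2p-2}}{1+\Sigma}+N^C\varpi .
\]
Eigenvalues of modulus at least $1/3$ contribute at most $12\Sigma$ to the numerator.
The others contribute at most $N^Ce^{-p}$. Absorbing the first part gives
$\mathbb P(\Sigma\ge1)\le N^C(\varpi+e^{-p})$. The linear case is the same, with no
contraction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
We double the length $h=2^{-n}/\eta$ of $I=[0,h]$ successively. Let $\varpi_h$ be the
probability that
\begin{equation}\label{ind}
\|G\|\le M,\qquad\|(1+T\cW)^{-1}\|\le M
\end{equation}
fails. For $h\sim N^{-20}$, both $G$ and $\cW$ are small on regular paths, so
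$\varpi_h\le\exp(-N^c)$.

Split $I$ into an earlier half and a later half, so that $G=G_1+G_2$ and
$\cW=\cW_1+\cW_2$. The operator $JTJ$ is retarded, hence $\cW_1T\cW_2=0$ and
\[
1+T\cW=(1+T\cW_1)(1+T\cW_2).
\]
By stationarity, \eqref{apriori} fails with probability at most $2\varpi_{h/2}$. Call an
event \emph{exceptional} if its probability is at most
$N^C(\varpi_{h/2}+e^{-\log^3N})$, with $C$ independent of $h$. We can choose $\vartheta$
so that $\{\vartheta<1\}$ is exceptional.

We shall prove \eqref{key} on $I$ outside an exceptional event. By \eqref{inv} this
implies \eqref{ind}, so $\varpi_h\le N^C(\varpi_{h/2}+e^{-\log^3N})$. There are
$O(\log N)$ doublings. All the exceptional events are thus negligible, and the
proposition follows.

\emph{Step 1: the operator $G'$.} For $K\le\eta^{1/2}$, \eqref{ur} gives
$\|G'(u^K)\|^2\prec K/\eta$. For larger $K$ we have $\|G'(r^K)\|\prec\eta^{-1/2}$, and
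Lemmas \ref{lem:sig} and \ref{lem:stein} apply. Outside an exceptional event,
\[
\|G'(u^K)\|\prec ML^{-1/2}\quad\text{for all }K .
\]
Multiplying $\vartheta$ by further cut-offs, we may assume these bounds on its support.

\emph{Step 2: the operator $B$.} Let $c^{(K)}$ be the part of $c_N$ coming from the
shell $P_K$. Then $B$ is the sum over $K,K'$ of $B(u^K,u^{K'})-X_0$, where
$X_0=4\delta_{KK'}c^{(K)}J_0\mathbf 1_IJ_0$. By symmetry assume $K'\le K$. The terms with
$K\le\eta^{1/2}$ are $\prec\eta^{-1/2}$.

Let $K>\eta^{1/2}$. By \eqref{ur}, $\|B(r^K,u^{K'})\|\prec1/\eta$. Since $B(v,v')$ uses
$v$ and $v'$ at equal times, $B[\Theta]$ depends only on the diagonal of the kernel
\eqref{Theta}. Now $\cU$ is Lipschitz and $\cU(t,t)=1$, so this diagonal is
$\mathbf 1_I(t)$ times the identity, up to $N^{-20}$ in $L^2_t$. The terms of
$B[\Theta]$ without $\Pi_L$ therefore give $X_0+O(N^{-1})$. The terms with $\Pi_L$ give
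a spatial multiplier of size $O(L^3K^{-2})$ between two factors $J_0$. Thus
$\|B[\Theta]-X_0\|\prec1/\eta$. Lemmas \ref{lem:sig} and \ref{lem:stein} yield
\[
\|B\|\prec M^2L^{-1/2}
\]
outside an exceptional event. We include this bound in $\vartheta$ as well.

\emph{Step 3: reduction of $GT_*G^*$ to a Gaussian mean.} Let $T_*\in\{1,T,T'\}$ and
$X(v,v')=G(v)T_*G(v')^*$. Let $\Theta_0$ be the value of $\Theta$ for $\cV=0$. In that
case $\cU\cC$ is the covariance of the stationary solution $Z$ of the linear equation, so
\[
X[\Theta_0]=\E X(P_KZ_I,P_{K'}Z_I).
\]
If $K,K'\le\eta^{1/2}$, both $X(u^K,u^{K'})$ and $X[\Theta_0]$ are $\prec\eta^{-1/2}$.
Otherwise both vanish unless $1/4\le K/K'\le4$, which we now assume.

We have $\cZ=T-T\cW\cZ$ and $\cZ^*=T^*-T^*\cW\cZ^*$. Insert \eqref{W}, and let
$\Theta_2$ be the contribution of $4G^*G$. The factors to the left of $\cW$ commute with
$P_{K'}$, and $GP_{K'}$ involves only frequencies $\lesssim K$ of $u$. By Step 2 and
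\eqref{three},
\[
\Theta=\Theta_0+\Theta_1+\Theta_2,\qquad\|\Theta_1\|\prec M^4L^{-1/2},\qquad
\|P_{K'}\Theta_2\|_\HS\prec M^3(L^3K/\eta)^{1/2}.
\]
For $z,z'$ as in \eqref{three},
\[
\la z,X[\Theta]z'\ra=\tr\big((J_0zJ_0P_K)^*\,T_*\,J_0z'J_0P_{K'}\Theta\cC\big).
\]
So \eqref{three} gives
\[
\|X[\Theta_0]\|\prec1,\qquad\|X[\Theta_1]\|\prec M^4L^{-1/2},\qquad
\|X[\Theta_2]\|\prec M^3L^3\eta^{-1}K^{-1/2}.
\]
The last two are $\prec L^{-1/4}$. Also $\|X(r^K,u^{K'})\|\prec1/\eta$. Apply Lemmas
\ref{lem:sig} and \ref{lem:stein} with $X_0=X[\Theta_0]$, and sum over $K,K'$. Outside an
exceptional event,
\[
\big\|GT_*G^*-\E[G(Z_I)T_*G(Z_I)^*]\big\|\prec L^{-1/4}.
\]
For $T_*=1$ this proves $\|G\|\prec1$.

\emph{Step 4: the cancellation.} Let $T_*=T_d$ be $T$ or $T'$. Removing the cut-offs at
frequency $\Omega$ changes the Gaussian mean by $O(N^{-1})$. It then becomes the
compression to $I$ of a Fourier multiplier. For $\tau\ge0$ we have
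$\E[\overline{\hat Z(t,k)}\hat Z(t-\tau,k)]=2\la k\ra^{-2}e^{(i\la k\ra^2-\gamma_k)\tau}$.
The symbol at $(\omega,a)$, with $0<|a|_\infty\le L$, is therefore
\[
\sum_k\bigg\{\frac{\la k\ra^{-2}(i+\Gamma_{k+a})}{\gamma_k+d_{k+a}+i\omega_k}
+\frac{\la k+a\ra^{-2}(-i+\Gamma_k)}{\gamma_{k+a}+d_k+i\omega_k}\bigg\},
\qquad\omega_k=\omega+2a\cdot k+|a|^2 .
\]
Here $|k|_\infty,|k+a|_\infty\le N$, and the second term comes from the complex
conjugate in the real part.

The terms with $|k|\le4L$ sum to $O(L/\eta)$. Let $|k|\sim K>4L$. The two denominators
differ by $O(LK^{s-1})$ and have modulus $\gtrsim K^s+\eta+|\omega_k|$. Moreover
$\Gamma_k\lesssim1/K$. The leading terms cancel, and the summand is
$\lesssim LK^{-3}(\eta+|\omega_k|)^{-1}$. By \eqref{A2} and the trivial bound, the shell
contributes $\prec(L/K)\min(1,K/\eta)\le L/\eta$. This completes the proof of
\eqref{key}. \qed

\subsection{Proof of Theorem \ref{thm:lin}}\label{ss:end}
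Let $I=[0,1/\eta]$, $\theta(t)=2\int_0^t\cM_N(u_N)\,dt'$ and $v=e^{i\theta}u_N$. By gauge
invariance, $v$ solves \eqref{eqN} with another Wiener process and the additional drift
$2i\cM_Nv$. As long as $\nn v\le N^\kappa$, its drift differs from $-\cA\nabla\tilde H(v)$ by
\[
b=2\cM_L\cA\Pi_Lv-2\cM_N\Gamma v,\qquad
\|\Gamma^{-1/2}b\|^2\prec L^3+\sum_KK^{s-1}\prec L^3 .
\]
Since $L^3|I|=1/L$, the stopped Girsanov density has bounded second moment. The initial
laws are comparable too. By the Cauchy--Schwarz inequality, \eqref{reg} and \eqref{key}
hold along $v$ outside a negligible event.

Let $R=(\partial_t+i\cC^{-1}+d)^{-1}$ with $d_k=\eta+(\gamma_k-\eta^2)_+$, so that
$R\cA=JT'J$. For a unit vector $e$, the function
$w(t)=e^{(\eta^2-\eta)t+i\theta(t)}U(t)e$ agrees on $I$ with the solution of
$w=R(\delta_0e)-R\cA\cV'w$. Here $\cV'$ is supported in $I$, and has there the form
\eqref{V} with $v$ in place of $u$. Hence \eqref{inv} holds for $\cW=J\cV'J$, and
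\[
w=R(\delta_0e)-R\cA\,\mathcal S\,R(\delta_0e),\qquad
\mathcal S=\cV'-\cV'J(1+T'\cW)^{-1}T'J\cV' .
\]
We have $\|\mathcal S\|\le N^3$ and $\|J\mathcal SJ\|\prec1$. Splitting the time
frequencies at $\Omega$ gives $R(\delta_0e)=Jx+y$, with $\|x\|\prec1$ and
$\|y\|\lesssim\Omega^{-1/2}$. The same is true of $(R\cA)^*(\delta_te')$ for every $t$
and every unit vector $e'$. Thus $\|w(t)\|\prec1$ on $I$, which is the theorem. \qed

\section{Gradient estimate}\label{sec:grad}

Let $\cL_N^\nu$ be the generator with $\Gamma+\nu$ in place of $\Gamma$, where
$0\le\nu\le1$. For a test function $F$ put $f_N^\nu=\lambda(\lambda-\cL_N^\nu)^{-1}F$.
This function is smooth and bounded by $\sup|F|$. Moreover
\begin{equation}\label{crude}
\|\nabla f_N^\nu(u)\|\lesssim\lambda(N+\|u\|)^C,\qquad
\|(\Gamma+\nu)^{1/2}\nabla f_N^\nu\|_{L^2(\rho_N)}^2\lesssim\lambda .
\end{equation}
For the first bound, make the diffusion matrix the identity by a linear change of
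variables. On a cube of half side $l$ in $\R^n$ centered at the origin, one has
\[
|\partial_if(0)|\le\frac nl\sup|f|+\frac l2\sup|\Delta f|
\]
by \cite[(3.15)]{GT}. Here $n\lesssim N^3$ and the drift is at most $(N+\|u\|)^C$. On a
cube of side $(N+\|u\|)^{-C'}$, the drift term is absorbed in the supremum of the
gradient weighted by the distance to the boundary. This proves the first bound. It
justifies \eqref{form} with $\varphi=f=f_N^\nu$, which gives the second.

\begin{proof}[{\bfseries Proof of Theorem \ref{thm:grad}}]
Differentiating the resolvent equation, we see that $\xi=\nabla f_N$ satisfies
\[
\cL_N\xi=\nabla^2H_N\,\cA^*\xi+\lambda(\xi-\nabla F).
\]
Let $\tau$ be the minimum of $1/\eta$ and the first time at which $\nn{u_N}\ge N^\kappa$
or $\|U(t)\|\ge N^\kappa e^{-\eta^2t}$. By Theorem \ref{thm:lin} and \eqref{reg},
$\mathbb P(\tau<1/\eta)$ is negligible. It\^o's formula for
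$e^{-\lambda t}U(t)^*\xi(u_N(t))$ gives
\begin{multline*}
\xi(u_N(0))=\E\Big[e^{-\lambda\tau}U(\tau)^*\xi(u_N(\tau))\\
+\int_0^\tau e^{-\lambda t}U(t)^*\big(\lambda\nabla F+\Lambda\xi
-4\la\cA u_N,\xi\ra u_N\big)dt\ \Big|\ u_N(0)\Big].
\end{multline*}
By \eqref{crude} and Lemma \ref{lem:mom}, the $L^2$ norm of the terminal term is
$\lambda$ times a negligible quantity.

The multiplier $\Lambda$ is supported on $|k|\lesssim N^{1/4}$, so
$\|\Lambda\xi\|\lesssim\eta^2N^{1/4}\|\Gamma^{1/2}\xi\|$. Phase rotations commute with
$\cL_N$, so $|\la iu,\xi\ra|\le\sup|\la iu,\nabla F\ra|$. Before time $\tau$ we have
$\|u_N\|\prec N^{1/2}$ and $\|\Gamma^{1/2}u_N\|\prec1$. Hence
\[
\|\la\cA u_N,\xi\ra u_N\|\prec N^{1/2}\big(1+\|\Gamma^{1/2}\xi\|\big).
\]
Integrate against $e^{-\eta^2t}$, and use stationarity and \eqref{crude}. We obtain
\[
\|\xi\|_{L^2(\rho_N)}\prec\lambda\big(N^{1/4}+N^{1/2}\eta^{-2}\big)
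\lesssim\lambda N^{\frac12-\frac s4}.\qedhere
\]
\end{proof}

\section{Removal of the cut-off and vanishing viscosity limit}\label{sec:lim}

\subsection{Convergence of the resolvents}
Theorem \ref{thm:grad} allows us to add a viscosity slightly larger than $1/N$. That is
exactly what is needed to absorb the errors in Proposition \ref{prop:tr}.

\begin{lem}\label{lem:comp}
Let $N/2\le N'\le N$ and $\Psi=\Psi_{N',N}$. Uniformly in $\nu\in[0,1]$ and $\lambda\ge1$,
\[
\|f_N^\nu\circ\Psi-f_{N'}^\nu\|_{L^2(\rho_{N'})}\prec\lambda N^{-s/8}.
\]
\end{lem}

\begin{proof}
Subtract the weak equations for $f_N^\nu$ and $f_N$, and test with
$\varphi=f_N^\nu-f_N$. In the norms of $L^2(\rho_N)$ this gives
$\lambda\|\varphi\|^2+\nu\|\nabla\varphi\|^2\le\nu\|\nabla\varphi\|\|\nabla f_N\|$. By
Theorem \ref{thm:grad},
\begin{equation}\label{visc}
\|f_N^\nu-f_N\|_{L^2(\rho_N)}\prec\lambda\nu^{1/2}N^{\frac12-\frac s4}.
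\end{equation}
For $\nu\le\nu_N:=N^{-1+s/4}$ the right side is at most $\lambda N^{-s/8}$. The same
holds for $N'$. Also $\Psi_*\rho_{N'}$ and $\rho_N$ differ by $\prec N^{-1}$ in total
variation. It is therefore enough to treat $\nu\ge\nu_N$.

Put $\tilde f=f_N^\nu\circ\Psi$ and $\tilde\cA=(D\Psi)^{-1}(\cA+\nu)(D\Psi^*)^{-1}$. A
change of variables gives
\[
\int\big(\lambda\tilde f\varphi+\la\tilde\cA\nabla\varphi,\nabla\tilde f\ra\big)p\,d\rho_{N'}
=\lambda\int(F\circ\Psi)\,\varphi\,p\,d\rho_{N'} .
\]
Subtract the equation for $f_{N'}^\nu$, regarded on $E_N$, and take
$\varphi=\tilde f-f_{N'}^\nu$. By Proposition \ref{prop:tr}, in the norms of $L^2(\rho_{N'})$,
\[
\lambda\|\varphi\|^2+\nu\|\nabla\varphi\|^2\prec
N^{-1}\|\nabla\varphi\|\|\nabla\tilde f\|+\lambda N^{-1/2}\|\varphi\|+\lambda^2N^{-10}.
\]
The last term accounts for the exceptional set, where we use \eqref{crude} and Lemma
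\ref{lem:mom}. Now $\|\nabla\tilde f\|\le\|\nabla\varphi\|+C(\lambda/\nu)^{1/2}$ by
\eqref{crude}. Since $N\nu\ge N^{s/4}$, Young's inequality gives
$\|\varphi\|\prec(N\nu)^{-1}+\lambda N^{-1/2}$, which suffices.
\end{proof}

Sum this estimate over dyadic scales and use Proposition \ref{prop:rho}. We obtain
functions $f^\nu$ such that
\begin{equation}\label{rate2}
\|f_N^\nu\circ S_N^{-1}-f^\nu\|_{L^2(\rho)}
+\Big|\int F'f_N^\nu\,d\rho_N-\int F'f^\nu d\rho\Big|\lesssim\lambda N^{-s/9}
\end{equation}
for every test function $F'$, uniformly in $\nu\in[0,1]$.

\subsection{Convergence of the processes}

\begin{proof}[{\bfseries Proof of Theorem \ref{thm:main}}]
We first prove tightness. Let $a_N(t)=\E|F(u_N(t))-F(u_N(0))|^4$. By Lemma
\ref{lem:mom}, $\|\cL_NF\|_{L^4(\rho_N)}\lesssim\log^CN$. It\^o's formula then gives
$a_N(t)\lesssim t^2+t^4\log^CN$. Expanding the fourth power and using \eqref{rate2}, we have
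\[
\Big|\lambda\int_0^\infty e^{-\lambda t}(a_N-a_{N_0})\,dt\Big|\lesssim\lambda N_0^{-s/9},
\qquad N\ge N_0 .
\]
For large $\lambda$ take $N_0=\min(N,\lceil\lambda^{27/s}\rceil)$. Then
$\int_0^{1/\lambda}a_N\,dt\lesssim\lambda^{-3}\log^C\lambda$ uniformly in $N$, and
consequently $\sup_N\int_0^1t^{-5/2}a_N(t)\,dt<\infty$. By stationarity and the
embedding $W^{3/8,4}\subset C^{1/8}$,
\begin{equation}\label{hol}
\sup_N\E\|F(u_N)\|_{C^{1/8}([0,t_0])}^4<\infty\qquad\text{for every }t_0 .
\end{equation}

Apply this to $F(u)=\phi(\Pi_Ku/R)$, where $\phi$ vanishes near zero and equals one
outside the unit ball. The bound is uniform in $R\ge1$, and
$\sup_N\rho_N(F\ne0)\to0$ as $R\to\infty$. Hence $\sup_{t\le t_0}\|\Pi_Ku_N\|$ is
bounded in probability. Together with \eqref{hol} for compactly supported $F$, this
shows that $\Pi_Ku_N$ is tight.

We next identify the limit. For bounded Borel $\varphi$ put
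$\mathcal P_t^N\varphi=\big(e^{t\cL_N}(\varphi\circ S_N)\big)\circ S_N^{-1}$. This Markov
semigroup preserves $(S_N)_*\rho_N$. For a test function $F$, we have
$F\circ S_N-F\to0$ uniformly. By \eqref{hol} and Proposition \ref{prop:rho},
\[
\|\mathcal P_t^NF-\mathcal P_{t'}^NF\|_{L^2(\rho)}\lesssim|t-t'|^{1/8}+N^{-1/3}.
\]
By \eqref{rate2}, the Laplace transforms of the bounded functions
$t\mapsto\mathcal P_t^NF$ converge in $L^2(\rho)$ for all $\lambda\ge1$. The
corresponding exponentials span a dense subspace of $L^1(0,\infty)$. It follows that
$\mathcal P_t^NF$ converges in $L^2(\rho)$ for each $t$, to a limit $\mathcal P_tF$ which
is continuous in $t$.

Test functions are dense in $L^2(\rho)$, each $\mathcal P_t^N$ contracts
$L^2((S_N)_*\rho_N)$, and $(S_N)_*\rho_N\to\rho$ in total variation. So $\mathcal P_t$
extends to a contraction of $L^2(\rho)$. For the same reasons,
$\mathcal P_t^N\varphi_N\to\mathcal P_t\varphi$ whenever the $\varphi_N$ are uniformly
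bounded and converge to $\varphi$ in $L^2(\rho)$. Hence $\mathcal P_t=e^{t\cL}$ is a
strongly continuous Markov semigroup preserving $\rho$. For $t_0\le\dots\le t_n$ and test
functions $F_0,\dots,F_n$, we also get
\[
\E\prod_{j=0}^nF_j(u_N(t_j))\longrightarrow
\int F_0\,\mathcal P_{t_1-t_0}\big(F_1\cdots\mathcal P_{t_n-t_{n-1}}F_n\big)\,d\rho .
\]
With tightness, this proves convergence in law to a stationary Markov process. The bound
\eqref{rate} is \eqref{rate2}.

Finally, \eqref{form} gives
\[
\lambda\int F'(F-f_N)\,d\rho_N=\int\la\cA\nabla F',\nabla F\ra\,d\rho_N
-\int(\cL_N^*F')\,(\lambda-\cL_N)^{-1}\cL_NF\,d\rho_N .
\]
The last term is $O(\lambda^{-1}\log^CN)$. Taking $N=\lceil\lambda^{27/s}\rceil$ and
using \eqref{rate2}, we obtain \eqref{gen}.
\end{proof}

\begin{proof}[{\bfseries Proof of Corollary \ref{cor:visc}}]
All the bounds in the preceding proof are uniform in $\nu\in[0,1]$. The same proof
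therefore constructs $u^\nu$, and shows that the whole family $u_N^\nu,u^\nu$ is tight.
By \eqref{rate2} and \eqref{visc}, for every large $N$,
\[
\|f^\nu-f^0\|_{L^2(\rho)}\lesssim\lambda\big(N^{-s/9}+(\nu N)^{1/2}\big).
\]
Thus $f^\nu\to f^0$ as $\nu\to0$. By \eqref{rate2}, also $f_N^\nu\circ S_N^{-1}\to f^0$
whenever $N\to\infty$ and $\nu\to0$. The passage from resolvents to finite dimensional
distributions is the same as above.
\end{proof}

\appendix
\section{Elementary results}\label{app}

\begin{lem}
Let $1\le K\lesssim N$, $k_0\in\mathbb Z^3$, $a\neq0$ and $\omega\in\R$. Then
\begin{gather}
\sum_{a'\ne0,\ |a'-k_0|_\infty\le K}\beta(a')\lesssim K^2,\label{A1}\\
\sum_{|k|_\infty\le K}\frac1{\eta+|\omega+2a\cdot k|}\prec K^2\beta(a)+K.\label{A2}
\end{gather}
For $f\in L^2(\R\times\T^3)$, the following bounds hold for operators on $\cH$:
\begin{gather}
\|J\Pi_NfJ\Pi_K\|_\HS^2\prec K^2\|\beta^{1/2}f\|^2+K\|f\|^2\quad\text{if }\Pi_0f=0,\label{A3}\\
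\big\|x\mapsto J\Pi_N\big(f\,\overline{J\Pi_Kx}\big)\big\|_\HS^2\prec K\|f\|^2.\label{A4}
\end{gather}
\end{lem}

\begin{proof}
In \eqref{A1}, the sum of $1/|a'|$ is $O(K^2)$, and so is the sum of $1/|a_*'|$ over
$|a_*'|\ge K$. The points with $|a_*'|\sim H\le K$ lie on $O(H^3)$ lines through the
origin, each of which contains $O(K/H)$ of them. They contribute $O(HK)$, and we sum over
dyadic $H$.

A level set of $a\cdot k$ is a translate of a plane lattice of covolume $|a_*|$. It has
$O(K^2/|a_*|+K)$ points in the cube. An interval of length $\eta$ contains
$O(1+\eta|a_*|/|a|)$ values of $a\cdot k$. It therefore corresponds to
$O(\eta(K^2\beta(a)+K))$ points $k$. Summing over such intervals gives \eqref{A2}.

For the last two bounds, expand the Hilbert--Schmidt norms in Fourier variables and use
\[
\int_\R\frac{d\omega'}{(\eta+|\omega'|)(\eta+|\omega'+b|)}
\lesssim\frac{\log(2+|b|/\eta)}{\eta+|b|}.
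\]
In \eqref{A3}, the coefficient of $|\hat f(\omega,a)|^2$ is at most the sum of this
expression over $k$, with $b=\omega+2a\cdot k+|a|^2$. The preceding count applies. In
\eqref{A4}, $b=\omega+\la k\ra^2+\la a-k\ra^2$. Fix one coordinate of $k$ and use the
divisor bound for sums of two squares. Each value of $|2k-a|^2$ is then taken $\prec K$
times, and the sum over these values costs only logarithms.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} Z. Ammari and V. Sohinger, Gibbs measures as unique KMS equilibrium states
of nonlinear Hamiltonian PDEs, arXiv:2102.12202.
\bibitem{BG} N. Barashkov and M. Gubinelli, A variational method for $\Phi^4_3$,
Duke Math. J. 169 (2020).
\bibitem{BD} M. Bou\'e and P. Dupuis, A variational representation for certain
functionals of Brownian motion, Ann. Probab. 26 (1998).
\bibitem{B1} J. Bourgain, Invariant measures for the 2D-defocusing nonlinear
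Schr\"odinger equation, Comm. Math. Phys. 176 (1996).
\bibitem{B2} J. Bourgain, Invariant measures for the Gross-Piatevskii equation,
J. Math. Pures Appl. 76 (1997).
\bibitem{BDNY} B. Bringmann, Y. Deng, A. R. Nahmod and H. Yue, Invariant Gibbs measures
for the three dimensional cubic nonlinear wave equation, Invent. Math. 236 (2024).
\bibitem{C} S. Chatterjee, Fluctuations of eigenvalues and second order Poincar\'e
inequalities, Probab. Theory Related Fields 143 (2009).
\bibitem{DH} Y. Deng and Z. Hani, Full derivation of the wave kinetic equation,
Invent. Math. 233 (2023).
\bibitem{DNY1} Y. Deng, A. R. Nahmod and H. Yue, Invariant Gibbs measure and global
strong solutions for the Hartree NLS equation in dimension three, J. Math. Phys. 62 (2021).
\bibitem{DNY2} Y. Deng, A. R. Nahmod and H. Yue, Random tensors, propagation of
randomness, and nonlinear dispersive equations, Invent. Math. 228 (2022).
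\bibitem{FHI} R. Fukuizumi, M. Hoshino and T. Inui, Non relativistic and ultra
relativistic limits in 2d stochastic nonlinear damped Klein--Gordon equation,
Nonlinearity 35 (2022), 2878, and its corrigendum.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential
equations of second order}, 2nd ed., Springer, 1983.
\bibitem{HM} M. Hairer and J. C. Mattingly, Ergodicity of the 2D Navier--Stokes equations
with degenerate stochastic forcing, Ann. of Math. 164 (2006).
\bibitem{H} M. Hoshino, Global well-posedness of complex Ginzburg--Landau equation with a
space-time white noise, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).
\bibitem{HIN} M. Hoshino, Y. Inahama and N. Naganuma, Stochastic complex Ginzburg--Landau
equation with space-time white noise, Electron. J. Probab. 22 (2017).
\bibitem{K} C. Kaneshiro, A new proof of the abstract random tensor estimate by Deng,
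Nahmod, and Yue, arXiv:2512.02250.
\bibitem{KC} M. Kobayashi and L. F. Cugliandolo, Quench dynamics of the three-dimensional
$U(1)$ complex field theory: geometric and scaling characterizations of the vortex tangle,
Phys. Rev. E 94 (2016).
\bibitem{LS} M. Lewin and J. Sabin, The Hartree equation for infinitely many particles II:
dispersion and scattering in 2D, Anal. PDE 7 (2014).
\bibitem{P} J. Polchinski, Renormalization and effective Lagrangians,
Nuclear Phys. B 231 (1984).
\bibitem{S} Y. Shenfeld, Exact renormalization groups and transportation of measures,
Ann. Henri Poincar\'e 25 (2024).
\bibitem{T} J. A. Tropp, Second-order matrix concentration inequalities,
Appl. Comput. Harmon. Anal. 44 (2018).
\bibitem{Z} Y. Zine, On the inviscid limit of the singular stochastic complex
Ginzburg--Landau equation at statistical equilibrium, arXiv:2212.00604.
\end{thebibliography}
\end{document}
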